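\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{expectation}[theorem]{Expectation}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Nef}{\operatorname{Nef}_1(X)}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Top}{\Omega^2_{\beta,\mathsf{top}}(X)}

\title{Based maps to Fano manifolds, finite generation, and Segal's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

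\begin{document}

\begin{abstract}
Let $X$ be any complex Fano manifold with a very general base point. We prove that each homology group of the space of based algebraic maps $\PP^1\to X$ is a finitely generated module over the ring of components. We deduce that the maps of class $\beta$ have the integral homology of the topological double loop space, in a range tending to infinity, as $\beta$ moves away from finitely many rational cones. Along those cones, inside the nef cone of curves, the comparison already fails for $H_0$. Thus the homological form of Segal's theorem holds for a Fano manifold exactly where its spaces of free rational curves are irreducible.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Algebraic and topological double loop spaces of Fano manifolds}

Throughout, $X$ is a complex Fano manifold of dimension $n>0$ and $x\in X$ is a very general point. Degrees are anticanonical and homology is integral.

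\begin{definition}
For $\beta\in H_2(X,\ZZ)$, let $M_\beta=\Omega^2_{\beta,\mathsf{alg}}(X)$ be the space of morphisms $f:\PP^1\to X$ of class $\beta$ with $f(\infty)=x$, and let $\Top$ be the corresponding space of continuous maps. Put $M=\coprod_\beta M_\beta$, and let $M^d$ be its part of degree $d$.
\end{definition}

Every rational curve through $x$ is free, so $M^d$ is smooth of dimension $d$. Bryan and Vakil \cite{BV} obtain part of Bott periodicity from the fact that $M_\beta$ approximates $\Top$ for flag varieties, and they record the expectation that this holds more widely. For Fano manifolds the expectation is known as the Cohen--Jones--Segal conjecture \cite{CJS,DLTT}. Its homological form is as follows.

\begin{expectation}\label{exp}
For each $i$, the map $H_i(M_\beta)\to H_i(\Top)$ is an isomorphism when $\beta$ lies sufficiently deep in the nef cone of curves $\Nef$.
\end{expectation}

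This is known for projective spaces \cite{Seg}, flag varieties \cite{BHMM} and toric varieties \cite{Gu}, and on certain cones for del Pezzo surfaces of degrees five and four \cite{DT,DLTT}. These proofs use explicit models of $M_\beta$. The statement is false for a cubic threefold, where the covers of a line form extra components.

There is also a general result in the limit. Given a component $\gamma$ of $M$, attach a small deformation of a member of $\gamma$ to $f\in M$ at a point near $\infty$, and smooth the node. Spaces of stable maps are smooth along trees of free curves, with normal crossing boundary and submersive evaluation. So on compact families this \emph{gluing} is well defined, commutative and associative up to homotopy. It makes $\Pi=\pi_0(M)$ a commutative monoid and $H_i(M)$ a $\ZZ[\Pi]$-module.

\begin{theorem}[Beraldo {\cite[Theorem 1.3.1, Lemma 3.4.2]{Ber}}]\label{thm:ber}
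There is $\gamma\in\Pi$ such that the inclusion induces isomorphisms $H_i(M)[\gamma^{-1}]\cong H_i(\Omega^2X)$ for all $i$.
\end{theorem}

Beraldo proves this for all rationally connected varieties, and on homotopy groups. It does not determine the homology of any individual $M_\beta$. For that one needs homological stability, which is our subject.

\subsection{Summary of main results}

\begin{theorem}\label{thm:fg}
For every Fano manifold $X$, the monoid $\Pi$ is finitely generated, and each $H_i(M)$ is a finitely generated $\ZZ[\Pi]$-module.
\end{theorem}

The analogue for Hurwitz spaces is due to Bianchi and Miller \cite{BM}, following Ellenberg, Venkatesh and Westerland \cite{EVW}.

The geometric input is a breaking theorem for curves with tangencies. A \emph{contact condition} on a germ of a curve in $X$ is either trivial, of cost $1$, or is given by an integer $m\ge1$ and a prime divisor $F$ on a smooth birational model $W\to X$. In the second case the lift of the germ must meet $F$ to order $m$, at a smooth point of $F$ on no other exceptional divisor. Its cost is $m$ times the log discrepancy of $F$.

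A \emph{contact family} $\cG$ is a component, whose curves dominate $X$, of the space of nonconstant maps $\PP^1\to X$ with $r\ge1$ distinct marked points satisfying given conditions. Its \emph{cost} is the sum of their costs. We say that $\cG$ \emph{splits} if its closure contains a union $f'\cup\gamma$ of two nonconstant curves meeting at a very general point of $X$, where $f'$ carries all the marked points and satisfies their conditions.

\begin{theorem}\label{thm:split}
For every $c$ there is $d_0(c)$ such that every contact family on $X$ of cost at most $c$ and degree at least $d_0(c)$ splits.
\end{theorem}

With trivial conditions this is Movable Bend-and-Break, proved for Fano threefolds in \cite{BLRT} and in coindex three in \cite{JO}. We need arbitrary conditions, because the boundary of $M$ produces them.

\subsection{Topological consequences}

Fix a norm on $H_2(X,\mathbb R)$.

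\begin{theorem}\label{thm:top}
There are a finite union $E$ of rational polyhedral cones, with $\partial\Nef\subset E\subset\Nef$, and constants $B_i$, with the following properties.
\begin{enumerate}
\item For nef $\beta$, the map $H_i(M_\beta)\to H_i(\Top)$ is surjective if $\beta$ has distance more than $B_i$ from $\partial\Nef$. It is bijective if $\beta$ has distance more than $B_i$ from $E$.
\item Every rational ray of $E$ in the interior of $\Nef$ contains infinitely many classes whose space of free maps is reducible.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:iff}
Let $C$ be a rational polyhedral cone with $C\setminus0$ in the interior of $\Nef$. The following are equivalent.
\begin{enumerate}
\item For each $i$, the map $H_i(M_\beta)\to H_i(\Top)$ is an isomorphism for all but finitely many $\beta\in C$.
\item The space of free maps of class $\beta$ is irreducible for all but finitely many $\beta\in C$.
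\end{enumerate}
\end{corollary}

Even where Expectation~\ref{exp} fails, the homology is under control.

\begin{corollary}\label{cor:poly}
For every Fano manifold and every $i$, the rank of $H_i(M^d)$ is a quasi-polynomial in $d$ for large $d$.
\end{corollary}

We do not treat homotopy groups, and our constants are not effective.

To prove Theorem~\ref{thm:fg}, we use Artin vanishing to push an $i$-cycle towards curves with $i+1$ large components. A microsupport estimate shows that these components can be deformed independently, and Theorem~\ref{thm:split} then produces a small free bubble on one of them.

Several ingredients have precedents. Li \cite{Li} used Lefschetz theorems to reach the boundary of moduli spaces of bundles. The independence of the components replaces the factorization of zastava spaces \cite{FM}. Passing to a cover to remove an orbifold point is familiar from \cite{KM}, and the local model in \S\ref{sec:bubble} is adapted from Drinfeld \cite{Dr}.

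\section{Quasimaps, contact families, and surgery}

Embed $X\subset\PP^N$ by $|-\mu K_X|$. This is defined over a countable algebraically closed field $k_0$, and we take $x$ generic over $k_0$. In general, \emph{generic} means generic over a countable field of definition of the objects already introduced. The \emph{locus} of a point is its Zariski closure over that field. For free curves we refer to \cite[II.3]{Kol}.

\subsection{Quasimaps}

Fix a degree $d$ and put $e=\mu d$. Let $X^\circ\subset X$ be a dense open set, defined over $k_0$, on which no coordinate vanishes and which meets no non-free rational curve of degree at most $d$. A map of degree $d$ with $y=f(\infty)\in X^\circ$ is given by polynomials
\begin{equation}\label{eq:zeros}
s_i(\zeta)=y_i\prod_{a=1}^e(\zeta-\zeta_{ia}),\qquad 0\le i\le N,\quad y_0=1,
\end{equation}
without a common root. We call the $\zeta_{ia}$ the \emph{zeros} of $f$. Let $Q\to X^\circ$ be the closure of the set of these tuples. Scaling the zeros makes each fiber $Q_y$ a cone, in which the coefficients of $\zeta^{e-j}$ have weight $j$.

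Removing the common factor from $q\in Q$ leaves a map, the \emph{core} of $q$. The roots of the common factor are the \emph{defects}. Each has a degree, that of the bubble tree which forms there. Write $d(q)$ for the degree of the core, and $\delta(q)$ for the total degree of the defects other than $\zeta=0$.

\begin{lemma}\label{lem:dim}
Let $T\subset Q_y$ be irreducible with general point $q$, and fixed pointwise by the $m$-th roots of unity. Then $\dim T\le(d(q)+\delta(q)/2)/m$.
\end{lemma}

\begin{proof}
The core is $g(\zeta^m)$, where $g$ is free and so moves in dimension $d(q)/m$. The nonzero defects come in orbits of size $m$. Curves of degree one are not free, so their union is a closed set missing $y$. A defect of degree one therefore has finitely many possible positions on a given core. There are at most $\delta(q)/2$ other nonzero defects.
\end{proof}

Let $P^+\to X^\circ$ be the projectivization of the cone $Q\times\mathbb A^1_\tau$, where $\tau$ has weight one, and let $P=\{\tau=0\}$. If $f(p)\in X^\circ$, the pair $(f(p+\tau/\zeta),\tau)$ defines a point of $P^+$, the \emph{quasimap of $f$ at $p$}. It tends to $P$ when a bubble forms at $p$. Suppose that the quasimaps at distinct points $p_j$ tend to $q_j\in P$. The core and the nonzero defects of $q_j$ belong to the bubble tree over $p_j$, so
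\begin{equation}\label{eq:sum}
\sum_j\bigl(d(q_j)+\delta(q_j)\bigr)\le d .
\end{equation}

\subsection{Contact families}

We use four elementary facts.

(C1) Consider $r$ conditions of total cost $\kappa$. Deformations of $f$ preserving them are controlled by a subsheaf of $f^*T_X$ of colength $\kappa-r$. Near a nontrivial marked point it is generated by $f^*T_W(-\log F)$ and the derivative of $f$. If $f$ passes through a generic point, this sheaf is generically spanned, so its $H^1$ vanishes. The space of marked maps is then smooth at $f$, and so is the space of stable maps at $f$ with free curves attached. The maps in a contact family of degree $d$ move in dimension $d+n-(\kappa-r)$.

(C2) By Hensel's lemma, a condition of cost $\kappa$ at $a$ depends only on the restriction of $f$ to the divisor $(2\kappa+1)a$, and the lift to $W$ varies holomorphically with the germ.

(C3) Suppose that the maps $\Phi(w,\cdot)$ satisfy a condition at $a(w)$, and that $w(\zeta)$ is holomorphic and nearly constant. Then $\Phi(w(\zeta),\zeta)$ satisfies the condition at the solution of $\zeta=a(w(\zeta))$. This is clear on $W$.

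(C4) Let $(g_w)_{w\in T}$ be an irreducible family of nonconstant marked maps dominating $X$. The order of vanishing along a marked section of $T\times\PP^1$ restricts to a valuation of $\CC(X)$, which is trivial or equal to some $m\ord_F$. So $T$ lies generically in a contact family $\langle T\rangle$, the family that it \emph{generates}. At a general point of the section, the map to $W$ has the form $(t,u)\mapsto(t_1,\dots,t_{n-1},u^m)$. In the trivial case the section submerses onto $X$. Hence any member of $\langle T\rangle$ close to a general $g\in T$ has the form
\[
g_{w(\zeta)}(\phi(\zeta))
\]
near each marked point. Here $w$ is nearly constant, $\phi$ is nearly the identity, and both vary holomorphically with the member. Its marked point is where $(w,\phi)$ crosses the section.

\subsection{Surgery}

Let $C$ be either $\PP^1$, or a curve of genus zero consisting of a neck $\{uv=\theta,\ |u|,|v|\le\epsilon_0\}$ and two fixed discs. Cut $C$ along disjoint circles into pieces $C^\nu$, the neck being one piece. Let $\omega$ be a list of small parameters, including $\theta$ if it is present.

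\begin{lemma}\label{lem:surgery}
Let $F^\nu(\cdot\,;\omega,w)$ be maps from the pieces to $X$, meromorphic in all variables and holomorphic near the circles. Suppose that for $\omega=0$ they agree along the circles, and that $\partial_wF^\nu$ is surjective there. Then there are holomorphic functions $w^\nu$ on $C^\nu$, depending holomorphically on $(\omega,w)$, such that the maps $F^\nu(\zeta;\omega,w^\nu(\zeta))$ agree along the circles. Moreover $w^\nu\equiv w$ whenever the $F^\nu(\cdot\,;\omega,w)$ already agree.
\end{lemma}

\begin{proof}
Use functions with absolutely summable Fourier series on the circles, and unknowns of the form $\eta_1(u)+\eta_2(v)$ on the neck. The linearized matching equation is $(\eta^\nu)\mapsto\partial_wF\cdot(\eta^\nu-\eta^{\nu'})$. It has a bounded right inverse: invert $\partial_wF$ on each circle and split the result by Laurent expansion. Apply the implicit function theorem on the image of this inverse.
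\end{proof}

In each application the glued maps are morphisms for $\omega$ outside a hypersurface, and they satisfy the conditions of a given family $\cG$ by (C3). They form an irreducible family containing smooth points of the moduli space that lie in $\cG$. So they all lie in $\cG$.

\begin{lemma}\label{lem:crit}
A contact family $\cG$ splits in each of the following cases.
\begin{enumerate}
\item Its closure contains a stable map with a node sent to a generic point, with positive degree on both sides and all marked points on one side.
\item There is a meromorphic family $\Phi(t,w,u)$, in $\cG$ for $t\ne0$, such that the limits of $\Phi(t,w,u)$ and $\Phi(t,w,t/v)$ as $t\to0$ both dominate $X$, the marked points stay away from $u=0$, and the regions $u\ne0$ and $v\ne0$ both carry positive degree in the limit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a family in $\cG$, with parameters $(t,w)$, whose limit at $t=0$ runs through the locus of the stable map. For general $w$ we may write its source as $uv=t^m$, where $u,v$ are coordinates on the two components at the node. Near the node, extend the map to a holomorphic map $F(u,v;t,w)$ on a polydisc. Use $F$ on the neck $uv=\theta$ and the given family on the two discs. The image of the node is generic, so $\partial_w$ is surjective on small circles around it. Lemma~\ref{lem:surgery}, with $\omega=(t,\theta)$, returns the given family when $\theta=t^m$. It gives a splitting when $\theta=0$ and $t\ne0$.

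(2) Put $F(u,v;w)=\Phi(uv,w,u)$. For general $w$, its only possible point of indeterminacy in a small bidisc is the origin. Take $\omega=(\epsilon,\epsilon',\theta)$ and $t=\theta-\epsilon\epsilon'$. Use $F(u+\epsilon,v+\epsilon';w)$ on the neck $uv=\theta$, and use $\Phi(t,w,u)$ and $\Phi(t,w,t/v)$ on the discs. All three are holomorphic if $t\ne0$. Surgery returns the given family when $\epsilon=\epsilon'=0$. When $\theta=0$ and $\epsilon,\epsilon'$ are general, it gives a curve with two nonconstant components, whose node dominates $X$ as $w$ varies.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $T$ be an irreducible family of stable maps in the closure of $\cG$. Choose a nonconstant component that dominates $X$, and mark a finite set on it containing its special points. If the family $\langle T\rangle$ generated by this component splits, then so does $\cG$.
\end{lemma}

\begin{proof}
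Choose a family $\Phi(t,w,\zeta)$ in $\cG$ tending to the component $g_w$ as $t\to0$, with $g=g_0$ general. Let $g'\in\langle T\rangle$ be near $g$, and write it as in (C4) on a disc around each marked point. On that disc use $\Phi(t,w+w(\zeta),\phi(\zeta))$. On the complement use a family that equals $\Phi(t,w,\zeta)$ when $g'=g$, and equals $g'$ when $t=w=0$. Such a family is obtained by adding the two perturbations in a tubular neighborhood of the graph of $g$.

Surgery with $\omega=(t,g')$ gives members of $\cG$ which converge to $g'$ away from its marked points, and whose marked points tend to those of $g'$. So the $g'$ that are limits of this kind contain an open set. They form a constructible set, hence a dense one. Let $g'$ tend to a splitting $f'\cup\gamma$ with generic node. A diagonal sequence in $\cG$ then converges to a stable map as in Lemma~\ref{lem:crit}(1).
\end{proof}

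\section{Proof of Theorem~\ref{thm:split}}

For a contact family $\cG$, let $\cG^{[L]}$ be the family generated by the maps $f\circ\psi$. Here $f\in\cG$, and $\psi$ has degree $L$, is totally ramified over the first marked point, and is unramified over the others. All preimages of marked points are marked. Up to their order this is a single family, since the possible $\psi$ form an irreducible variety.

We state the three steps first and prove them afterward.

\begin{proposition}\label{prop:covers}
Fix $c$ and $R$. Suppose that $\cG$ has cost at most $c$, has sufficiently large degree, and does not split. Then there are a prime $p\ge R$ and a contact family $\cG_1$, of degree $d_1\ge R^2$ and cost at most $d_1/R$, such that $\cG_1^{[p]}$ does not split.
\end{proposition}

\begin{proposition}\label{prop:bounded}
There is $c_0=c_0(n)$ with the following property. For $R$ large and $\cG_1,p$ as above, there is a contact family $\cG_2$, of cost at most $c_0$ and degree at least $R-c_0$, such that $\cG_2^{[L]}$ does not split for any $L\le p$.
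\end{proposition}

\begin{proposition}\label{prop:bubble}
For every $c$ there is $L_0(c)$ such that, if $\cG$ has cost at most $c$ and degree at least $L_0(c)$, then $\cG^{[L]}$ splits for some $L\le L_0(c)$.
\end{proposition}

Taking $R>L_0(c_0)+c_0$ proves Theorem~\ref{thm:split}.

The first and third steps use the same subfamily of $\cG$. Take a generic member $f$, with marked points $a_j\ne0,\infty$ of costs $\kappa_j$, and put
\[
D=[0]+\sum_j(2\kappa_j+1)[a_j],\qquad \varphi=f|_D,\qquad y=f(\infty).
\]
Let $G\subset Q_y$ be a component through $f$ of the space of maps restricting to $\varphi$ on $D$. By (C1) and (C2) we have $G\subset\cG$, and
\begin{equation}\label{eq:G}
\dim G\ge d-n(3c+1).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:covers}}

Filter the coordinate ring of $\overline G$ by weight. Let $\Sigma\subset Q_y$ be the spectrum of the associated graded ring, and let $H(t)$ be its Hilbert series. The points of $\Sigma$ are limits of maps $g(\zeta/\tau)$ with $g\in G$ and $\tau\to0$, so in these limits all marked points tend to $0$. We estimate
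\[
\operatorname{vol}=\lim_{t\to1}(1-t)^{\dim G}H(t)>0
\]
in two ways. Constants $C$ do not depend on $d$ or $\cG$.

The variety $\overline G$ is a component of a set defined by equations of bounded degree in $(N+1)e$ variables, since the jet conditions are linear. So $\deg\overline G\le\exp(Cd)$ by B\'ezout. Pass to the initial ideal for a monomial order refining the weight. Then $\operatorname{vol}=\sum_I m_I/w_I$, where $I$ runs over sets of $\dim G$ variables, $w_I$ is the product of their weights, and $m_I$ is the multiplicity of the corresponding coordinate subspace. The standard monomials counted by $m_I$ are linearly independent over the polynomials in the variables of $I$, so $m_I\le\deg\overline G$. There are only $N+1$ variables of each weight. By \eqref{eq:G} and Stirling's formula,
\begin{equation}\label{eq:upper}
\log\operatorname{vol}\le-d\log d+Cd .
\end{equation}

Let $\sigma_m$ be the dimension of the locus in $\Sigma$ fixed by the $m$-th roots of unity. The pole of $H$ at a primitive $m$-th root has order at most $\sigma_m$. To see this, reduce by a prime filtration to a graded domain. Either its spectrum is fixed, or we can divide by a variable of weight not divisible by $m$. Doing so changes neither the pole order nor the fixed locus, and we use induction on dimension.

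It follows that multiplying $H$ by the $\sigma_m$-th power of the $m$-th cyclotomic polynomial, for all $m$, gives an integer polynomial. Evaluation at $1$ gives $\operatorname{vol}\cdot\prod_{p^a}p^{\sigma_{p^a}}\ge1$. By Lemma~\ref{lem:dim}, $\sigma_m\le d/m$. Mertens' estimate $\sum_{p^a\le d}p^{-a}\log p=\log d+O(1)$ and \eqref{eq:upper} now give
\[
\sum_{p\le d}\Bigl(\frac dp-\sigma_p\Bigr)\log p\le Cd,
\]
with all terms nonnegative. Given $\eta>0$, apply Mertens' estimate to an interval $[d/A^2,d/A]$, with $A$ large and fixed. For large $d$ we find a prime $p$ in it with $\sigma_p\ge(1-\eta)d^*$, where $d^*=d/p\ge A$.

Let $q$ be a generic point of a largest component of this fixed locus. Its core is $g(\zeta^p)$. Put $d_1=\deg g$ and $\delta_1=\delta(q)/p$. Then
\[
d_1+\delta_1\le d^*,\qquad d_1+\delta_1/2\ge(1-\eta)d^* .
\]
Hence $\delta_1\le2\eta d^*$ and $d_1\ge(1-2\eta)d^*$, and the based maps $g$ move in dimension at least $(1-3\eta)d^*$. Mark on $g$ first the origin and then the images of the other defects. Let $\cG_1$ be generated by its locus over a field of definition of $\cG$. By (C1) its cost is at most $1+5\eta d^*$. By Lemma~\ref{lem:descent}, $\cG_1^{[p]}$ does not split. It remains to take $\eta$ small, then $A$ large, then $d$ large. \qed

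\subsection{Proof of Proposition~\ref{prop:bounded}}

Put $k=\lfloor d_1/R\rfloor\ge R$ and $R'=R-n-4$. The maps in $\cG_1$ move in dimension at least $d_1-k$. Prescribe the values $y_j$ of a generic member at $k$ generic points $p_j$. Require the quasimap at each $p_j$ to lie on $R'$ generic hyperplane sections of $P^+_{y_j}$. A family of dimension at least $3k$ remains.

Its closure in the projective space of tuples of polynomials meets the $k$ hyperplanes $s_0(p_j)=0$. So there is an arc $f_t$ in $\cG_1$ along which a bubble forms at every $p_j$. The limits $q_j\in P_{y_j}$ lie on $R'$ generic hyperplanes. Their loci, over a field containing the $y_j$, therefore have dimension at least $R'$.

By Lemma~\ref{lem:dim} and \eqref{eq:sum}, the numbers $x_j=d(q_j)+\delta(q_j)-R'$ satisfy $x_j\ge\delta(q_j)/2$ and $\sum x_j\le k(n+5)$. There are at most $k+1$ marked points. So for some $j$ we have $x_j\le3(n+5)$, at most three marked points tend to $p_j$, and the first one does not. Let $g$ be the core of this $q_j$, marked by the origin and then by its other special points. Let $\cG_2$ be generated by its locus. By (C1), its cost is bounded in terms of $n$, and its degree is at least $R'-x_j$.

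For $L\le p$, choose a convergent family of covers $\psi_t$ of degree $p$, totally ramified over the first marked point and with a point of ramification index $L$ over $p_j$. At that point, the limit of $f_t\circ\psi_t$ has the component $g(\zeta^L)$. By Lemma~\ref{lem:descent}, $\cG_2^{[L]}$ does not split. \qed

\subsection{Proof of Proposition~\ref{prop:bubble}}\label{sec:bubble}

We first produce a bubble through a generic point that does not absorb any marked point.

\emph{Step 1: a divisor.} Let $\widehat G\subset Q_y\times\mathbb A^1$ be the closure of the pairs $(g(\zeta/\tau),\tau)$ with $g\in G$. The function $\lambda=s_0(0)$ has weight $e$, and $\tau$ has weight one. Let $m$ be the constant defined in Step 3, and assume $e>m$. Then $\tau^m/\lambda$ has negative weight, so it is not regular on the normalization of $\widehat G$. Thus there is a prime divisor on the normalization with
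\begin{equation}\label{eq:ratio}
\ord\lambda>m\ord\tau .
\end{equation}
Its generic point has a defect at $0$, because $s(0)$ is proportional to $\varphi(0)$. By Lemma~\ref{lem:dim} and \eqref{eq:G}, this defect has degree at most $c_1=n(3c+1)+1$. Assume also that $d>c_1$.

Take an arc transverse to the divisor, and let $f$ vary in $\cG$. We get a family $s(t,w)$, $\tau(t,w)$ in which $(D,\varphi)$ depends only on $w$, and in which the values at $0$ and at $\infty$ each dominate $X$. If $\ord\tau=0$, rescale so that $\tau=1$.

\emph{Step 2: a finite-dimensional model.} Take a small disc $\mathbb D$ around $0$. Let $\pi(\zeta)$ be the monic equation of the part of $\tau D$ in $\mathbb D$. This part is either all of $\tau D$ or just the origin. From a fixed finite list, choose local equations $F=(F_1,\dots,F_{N-n})$ for $X$, homogeneous of degree at least two, and a Jacobian minor $J$ that does not vanish on the core over $\overline{\mathbb D}$. Then $J(s)$ is a unit times a monic polynomial $\chi$ of bounded degree. Divide:
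\[
s=\bar s+\chi^2\pi h,\qquad \deg\bar s<\deg(\chi^2\pi).
\]
For $t\ne0$ the data $(D,\varphi,\tau,\chi,\bar s)$ satisfy the following conditions:
\begin{itemize}
\item $\tau\ne0$, $\bar s_0(0)\ne0$, and the vector $\bar s$ is nonzero at the roots of $\chi\pi$;
\item $\chi$ divides $J(\bar s)$, and $\chi^2\pi$ divides $F(\bar s)$;
\item $\bar s$ represents $\varphi(\zeta/\tau)$ modulo $\pi$.
\end{itemize}
They define a quasi-affine scheme $\cL$, belonging to a finite list that depends only on $X$ and $c$.

Conversely, replace the data by a nearby point of $\overline{\cL}$ and keep $h$. The new tuple $\tilde s$ has $F(\tilde s)=\chi^2\pi\epsilon$ with $\epsilon$ small, and $J(\tilde s)$ is $\chi$ times a unit. Add $\chi\pi\eta$ to the $N-n$ coordinates used in $J$. After multiplying by the adjugate of the Jacobian matrix and dividing by $\chi^2\pi$, the equation $F=0$ reads
\[
(\text{unit})\,\eta+O(\epsilon)+O(\eta^2)=0 .
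\]
It has a unique small solution, which is holomorphic in the data and vanishes if $\epsilon=0$. For a point of $\cL$ the result is a morphism $\mathbb D\to X$ with the prescribed jets and with $\lambda=\bar s_0(0)$.

\emph{Step 3: freeing the bubble.} Stratify each $\cL$, and the space of pairs $(D,\varphi)$, so that the closure of each stratum of $\cL$ has a resolution that is smooth over a stratum of pairs, with relative normal crossing boundary. The functions $\lambda$ and $\tau$ vanish only on the boundary. Let $m$ be the largest multiplicity of $\lambda$ on a boundary component. It depends only on $X$ and $c$.

For general $w$ our family lifts to one of these resolutions. By \eqref{eq:ratio}, its limit lies on a boundary component $\{t_1=0\}$ along which $\lambda$ vanishes and $\tau$ does not. Write $t_1=t^au(t,w)$ with $u$ a unit. Replace $t_1$ by $\sigma u(t,w)$ for a new parameter $\sigma$, and keep the other local coordinates, including $(D,\varphi)$. Step 2 gives maps on $\mathbb D$. Surgery with $\omega=(t,\sigma)$ joins them to the original family outside $\mathbb D$, and returns the original family when $\sigma=t^a$.

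Fix a general small $t\ne0$. We obtain a family in $\cG$, with parameters $(\sigma,w)$, in which the marked points stay away from $0$, and $s(0)$ vanishes at $\sigma=0$ to an order between $1$ and $m$.

\emph{Step 4: the cover.} Expand the vector $s=\sum c_j(\sigma,w)\zeta^j$ on $\mathbb D$. Let the first edge of its Newton polygon end at $j$, and put $L=\ord_\sigma c_0-\ord_\sigma c_j$, so that $1\le L\le m$. After the base change $\sigma\mapsto\sigma^j$, the tuple $s(\sigma^Lz)/\lambda$ tends to a nonconstant vector of polynomials. Its value at $z=0$ dominates $X$.

Move the first marked point to $\infty$ by a M\"obius transformation fixing $0$, and substitute $\zeta=u^L$. The result is a family in $\cG^{[L]}$ satisfying Lemma~\ref{lem:crit}(2), with $\sigma$ in place of $t$. \qed

\subsection{Splitting with fixed ends}

Put $m_0=d_0(1)$, and place the first marked point of $\cG$ at $0$. Let $\ev_0$ be the leading term of the map there. It lies in the punctured normal bundle of $F$, or in $X$ if the condition is trivial. Let $\ev=(\ev_0,\ev_\infty)$.

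\begin{corollary}\label{cor:ends}
Suppose that $\cG$ has cost at most $c$ and degree large in terms of $c$. For each component of a general fiber of $\ev$ there are a map $f'$ and an integer $1\le m\le m_0$ such that, for general $a$, the closure of the component contains $f'$ with a curve of degree $m$ attached at $a$.
\end{corollary}

\begin{proof}
If the curve $\gamma$ in a splitting has degree more than $m_0$, split it again and smooth the first node. Repeating Theorem~\ref{thm:split}, we find in the closure of $\cG$ a comb with $n+1$ free teeth of degree at most $m_0$. Take this comb to be generic. Let $S\subset X$ be the irreducible variety swept out by the deformations of the handle with $\ev_0$ fixed. If some tooth is not contained in $S$, smoothing it into the handle increases $\dim S$. After at most $n$ such steps, all remaining teeth lie in $S$.

Smoothing one of these does not change $S$. Indeed, the nodal curves with the given $\ev_0$ form a divisor in the fiber of $\ev_0$, they lie in $S$, and their nodes dominate $S$. Apply Lemma~\ref{lem:surgery} with target $S$, using these curves as the parameters $w$ and a neck in the smooth locus of $S$. This smooths a general one inside $S$ and preserves $\ev_0$. So the curves in $S$ fill the whole component of the fiber. The other teeth still lie in $S$, as they remain attached at general points of $S$.

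Now smooth all teeth but one. The map $\ev$ has the same generic rank on the resulting boundary divisor as on $\cG$, namely $n+\dim S$. Its fibers are therefore transverse to that divisor at a general point. Moving the tooth along the handle does not change $\ev$. This proves the claim for one component of a general fiber, and monodromy permutes the components transitively.
\end{proof}

\section{Proof of Theorem~\ref{thm:fg}}

Fix $K\ge1$. Let $\cB$ be the space of tuples $(p_1,\dots,p_K;y_1,\dots,y_K)$, with distinct $p_j\in\mathbb A^1$ and $y_j\in X^\circ$. Let $\cZ\to\cB$ be the space of maps of degree $d$ with $f(p_j)=y_j$. This morphism need not be smooth, but $\cZ$ is smooth and
\[
\dim\cZ-\dim\cB=d+n-nK .
\]
Fix $b\in\cB$ with all $y_j=x$ and all $p_j\ne0$. Let $Z^d$ be the preimage of a small ball around $b$, and put $Z=\coprod_d Z^d$.

Let $\Gamma\subset P$ consist of the points
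\[
(\zeta-1)^{\mu m}\zeta^{e-\mu m}\,y,\qquad 1\le m\le m_0 .
\]
Let $U_j\subset Z^d$ be the set where the quasimap at $p_j$ lies in a small neighborhood of $\Gamma$ in $P^+$. Such maps have a small bubble beside $p_j$. Put $U_I=\bigcap_{j\in I}U_j$. All neighborhoods are semialgebraic, and so small that these homotopy types do not depend on their size.

\begin{proposition}\label{prop:push}
Fix $k\le K$. For large $d$ and $i<k$, the map $H_i(U_1\cup\dots\cup U_k)\to H_i(Z^d)$ is surjective.
\end{proposition}

\begin{proposition}\label{prop:unglue}
For large $d$, gluing bubbles at points of small circles around the $p_j$, $j\in I$, gives a surjection
\[
\bigoplus_{1\le m_j\le m_0}H_*\Bigl(Z^{d-\sum m_j}\times\prod_{j\in I}(M^{m_j}\times S^1)\Bigr)\longrightarrow H_*(U_I).
\]
\end{proposition}

\subsection{Finite generation}

We first deduce the theorem. Let $R$ be the polynomial ring over $\ZZ$ on the components of $M$ of degrees $1,\dots,m_0$. A copy $R_j$ of $R$ acts on $H_*(Z)$ by gluing near $p_j$. For a set $S$ of indices, put $R_S=\bigotimes_{j\in S}R_j$.

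We claim that $H_i(Z)$ is finitely generated over $R_S$ whenever $|S|\ge\binom{i+2}2$. Use induction on $i$, and write $S=S_0\sqcup S'$ with $|S_0|=i+1$. Each $H_i(Z^d)$ is a finitely generated group, so we may ignore finitely many $d$.

Gluing a tiny bubble at a point indexed by $S'$ preserves the sets $U_j$ for $j\in S_0$. Their Mayer--Vietoris spectral sequence is thus one of $R_{S'}$-modules. By Proposition~\ref{prop:unglue}, the K\"unneth formula and induction, the terms $H_a(U_I)$ with $a<i$ are finitely generated over $R_{S'}$. For the same reason, the image of $H_i(U_j)$ in $H_i(Z)$ lies in the sum of $R_j^+H_i(Z)$ and a finitely generated $R_{S'}$-module, where $R_j^+$ is the augmentation ideal. By Proposition~\ref{prop:push}, $H_i(Z)/R^+_{S_0}H_i(Z)$ is finitely generated over the Noetherian ring $R_{S'}$. The claim follows from the graded Nakayama lemma.

Rescaling $f(z)$ to $f(Az)$, with $A$ large, sends compact subsets of $M$ into $Z$. It defines a map $H_i(M)\to H_i(Z)$. This map is injective: a left inverse comes from using $p_1$ as the base point, since evaluation at one point is a topological fibration near $x$. Sliding a bubble through the region where $f(Az)$ is near $x$ shows that each $R_j$ acts on the image through the action of $R$ on $H_i(M)$.

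Thus $H_i(M)$ is a submodule of a finitely generated $R_S$-module, and so is finitely generated over $R$. The case $i=0$ shows that $\Pi$ is finitely generated. This proves Theorem~\ref{thm:fg}, given the two propositions.

\subsection{Tame vectors}

A tangent vector to the space of maps at $f\in Q$ is \emph{$C$-tame} if it is induced by a motion of the data in \eqref{eq:zeros} with
\[
|\dot y|\le C,\qquad|\dot\zeta-\dot\zeta'|\le C|\zeta-\zeta'|.
\]
Here $\zeta,\zeta'$ range over the zeros and the origin, which is at rest. The velocities then extend to a Lipschitz function $\ell$ on $\CC$ with $\ell(0)=0$.

\begin{lemma}\label{lem:tame}
After shrinking $X^\circ$, there is a conic stratification of $Q$ over $k_0$ with the following properties. Each stratum $S$ is smooth over $X^\circ$. The stabilizer and the pattern of defects, including the multiplicity at $0$, are constant on $S$. If morphisms $f_\nu$ tend to $q\in S$, then along a subsequence every $v\in T_qS$ is a limit of $C$-tame vectors at the $f_\nu$, for some $C$.
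\end{lemma}

\begin{proof}
Ordering the zeros gives a finite cover of $Q$. Cut its locus of morphisms into smooth conic pieces on which each difference $\zeta-\zeta'$ vanishes identically or nowhere. Resolve the closure of each piece equivariantly, with normal crossing boundary. Stratify $Q$, and refine the normal crossing strata, so that each of the latter submerses onto a stratum of $Q$.

A subsequence of the $f_\nu$ lifts to a convergent sequence in one resolution. At its limit, $v$ lifts to a vector tangent to the boundary components. Extend this to a local vector field tangent to the boundary. Each nonzero difference is a monomial times a unit, so its logarithmic derivative is bounded. The other properties follow by refinement and generic smoothness.
\end{proof}

Let $q\in S$ have core $g$. A basis of $T_qS$ gives sections $\xi_\alpha$ of $g^*T_X$, which span at $\infty$, and velocities $\dot a_\alpha$ for each defect $a$. Let $V(q)$ be the space of first order deformations $(v,(\dot a))$ of the core and the defects with the following property. Near each defect $a$, and near $a=0$, we can write
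\[
v=\sum h_\alpha\xi_\alpha,\qquad\dot a=\sum h_\alpha(a)\dot a_\alpha,
\]
with $h_\alpha$ holomorphic, and with $h_\alpha(0)=0$ when $a=0$. The $\xi_\alpha$ generate a free module of rank $n$ at the origin. So $V(q)$ contains a subspace of $T_qS$ of codimension at most $n$.

Choosing scales $\tau_j\ne0$ lifts the quasimaps at the $p_j$ to $Q$. Let $\rho_j$ be the squared norm of the coefficients of $\operatorname{Res}(s_0,\sum u_is_i)$, a polynomial in the $u_i$, for the $j$-th quasimap. It vanishes exactly when there is a defect.

\begin{lemma}\label{lem:local}
Consider a sequence in $\cZ$ over a compact subset of $\cB$, with scales making its quasimaps bounded. Suppose that $\tau_j\to0$ and that the $j$-th quasimap tends to $q$. Let $v\in V(q)$. Along a subsequence there are tangent vectors which fix the scales, whose $j$-th components tend to $v$, along which $\log\rho_j$ has bounded derivative, and whose other components are $O(\tau_j)$.
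\end{lemma}

\begin{proof}
Lift the $\xi_\alpha$ to tame vectors $\xi_{\alpha,\nu}$, with Lipschitz functions $\ell_\alpha$. Take small discs around the defects and the origin, on whose boundaries the $\xi_\alpha$ span. On the discs take the sections $\sum h_\alpha\xi_{\alpha,\nu}$ of $f_\nu^*T_X$. On the complement take any holomorphic sections tending to $v$. The differences on the circles tend to zero. Express them in terms of the $\xi_{\alpha,\nu}$ and split the coefficients by Laurent expansion, choosing the constants so that the corrections vanish at the origin.

This gives global sections tending to $v$. On the discs they equal $\sum h_{\alpha,\nu}\xi_{\alpha,\nu}$, where $h_{\alpha,\nu}\to h_\alpha$ and $h_{\alpha,\nu}(0)=0$. They move the zeros in the discs by the uniformly Lipschitz function $\ell=\sum h_{\alpha,\nu}\ell_\alpha$.

The resultant is the product of the linear forms $\sum u_is_i(\zeta_{0a})$. If $\zeta_{0a}$ lies in a disc, the derivative of each $s_i(\zeta_{0a})$ is bounded by a multiple of its size. The product of the remaining forms has a nonzero limit and bounded derivative. This bounds the derivative of $\log\rho_j$.

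Near the origin $\ell=O(|\zeta|^2)$, with local Lipschitz constant $O(|\zeta|)$. In the coordinate $z=p_j+\tau_j/\zeta$, this vector field is $O(\tau_j)$, and its Lipschitz constant away from $p_j$ is $O(\tau_j)$. Move the other points $p_l$ with it. Their differences from the zeros in this disc then have logarithmic derivative $O(\tau_j)$. The remaining zeros lie within $O(\tau_j)$ of $p_j$, and their symmetric functions contribute $O(\tau_j)$. Finally $\dot y_l$ is the value at $p_l$ of $\sum h_{\alpha,\nu}(\xi_{\alpha,\nu}+\ell_\alpha f'_\nu)$. The brackets are bounded by tameness, and $h_{\alpha,\nu}=O(\tau_j)$ at $p_l$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:push}}

Let $A=\ZZ/l$. It suffices to show, for all $l$, that a class $\alpha\in H^i(Z^d,A)$ vanishing on $\bigcup U_j$ is zero. The same then holds with coefficients $\mathbb Q/\ZZ$, which is dual to the proposition.

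Products with $\cB$ below are fibered over the values $y_1,\dots,y_k$. Embed $\cZ$ in $\cB\times(P^+)^k$ by the first $k$ quasimaps, and take the derived direct image of the constant sheaf $A$. By proper base change, its cohomology on the fiber over $b$ is $H^*(Z^d,A)$. Let $\cF$ be its restriction to $\cB\times P^k$.

Put $r=\lfloor(d-nK)/k\rfloor-2$. Let $\Omega\subset P$ be the open union of the strata of relative dimension at least $r$ over $X^\circ$.

\emph{Step 1: it suffices to show that $\alpha$ vanishes in $H^i(\Omega_x^k,\cF)$.} Let $Y$ be smooth, of pure dimension, and locally closed in $\cB\times\PP^{N'}$. The direct image of $A$ from $Y$, restricted to the fiber over $b$, lies in ${}^pD^{\ge\dim Y-\dim\cB}$. By Artin vanishing \cite[4.1]{BBD}, restriction to a linear subspace of codimension $c$ is injective on its cohomology in degrees at most $\dim Y-\dim\cB-c$. For a generic hyperplane, the restriction is the corresponding complex for the hyperplane section of $Y$.

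Cut $\cZ$ in this way by $r$ generic hyperplanes in each of the $k$ factors $P^+$. In each factor, their intersection misses $P_x\setminus\Omega$. The result $Y$ has $\dim Y-\dim\cB\ge2k$. Now embed $Y$ using the projective space of tuples $s(z)$, and restrict to the $k$ hyperplanes $s_0(p_j)=0$. All these restrictions are injective on $H^i$. A sequence in $Y$ approaching the last linear section over $b$ bubbles at every $p_j$. It therefore approaches a fixed compact subset of $\Omega_x^k$. This proves Step 1.

At a point $(q_1,\dots,q_k)\in\Omega^k$ of the support of $\cF$, Lemma~\ref{lem:dim} and \eqref{eq:sum} give
\begin{equation}\label{eq:good}
d(q_j)+\delta(q_j)/2\ge r,\qquad d(q_j)+\delta(q_j)\le r+c,
\end{equation}
where $c=nK+3k$. Thus $\delta(q_j)\le2c$. For large $d$, Lemma~\ref{lem:dim} also shows that $q_j$ has trivial stabilizer, so we may compute microsupports on the cones.

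\emph{Step 2: the microsupport.} Work over a small relatively compact neighborhood of $b$. Let $\Lambda_j$ be the closure of the set of $j$-th components of covectors in $SS(\cF|_{\cB\times\Omega^k})$. The $j$-th factor is understood to include $y_j$. We claim that the covectors of $\Lambda_j$ over $q\in\Omega$ annihilate $V(q)$.

The cone over $\cZ$ is a closed submanifold of the open set where $\rho=|\tau_1\cdots\tau_k|^2\rho_j$ is positive. Apply the estimate for open embeddings \cite[Theorem 6.3.1]{KS} to the graph of $\rho$, and then the estimate for restriction to $\tau=0$ \cite[Corollary 6.4.4]{KS}. Together they show that each covector in $SS(\cF)$ is a limit of covectors $\eta$, at points of the cone over $\cZ$, such that
\begin{equation}\label{eq:ss}
\eta(\xi)=\epsilon\,\xi(\log\rho_j)
\end{equation}
for all tangent vectors $\xi$ fixing the scales, where $\epsilon\to0$.

Take a sequence in $SS(\cF)$ whose $j$-th components converge. Approximate its terms as in \eqref{eq:ss}, so closely that $\epsilon\to0$ and that $\tau_j$ times the other components tends to zero. Inserting the vectors of Lemma~\ref{lem:local} into \eqref{eq:ss} proves the claim.

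\emph{Step 3: each factor raises the degree.} Call a complex $\cK$ on $\cB\times\Omega^j$ \emph{admissible} if it is constructible for a stratification over $k_0$, is supported where \eqref{eq:good} holds, and near $b$ has the $l$-th component of its microsupport in $\Lambda_l$ for all $l\le j$. The restriction of $\cF$ is admissible. Let $\iota$ be the inclusion $\Omega\subset P$ in the last factor, and $\pi$ the projection along the fibers of that factor. Put
\[
\Theta\cK=R\pi_*\bigl((R\iota_*\cK)_{P\setminus\Gamma}\bigr),
\]
where the subscript denotes restriction followed by extension by zero. The sets $\Omega$ and $\Gamma$ involve only the last factor, and the $\Lambda_l$ are closed. So $\Theta\cK$ is admissible by \cite[Theorem 6.3.1, Corollary 6.4.5, Proposition 5.4.4]{KS}.

We claim that if $\cK$ lies in degrees $\ge a$ near $b$, then $\Theta\cK$ lies in degrees $\ge a+1$ near $b$. Since $x$ is generic, we may shrink the neighborhood so that it meets only strata on which $y_j$ dominates $X$.

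A nonzero local section of $\mathcal H^a(\Theta\cK)$ is a section of $\iota_*\mathcal H^a\cK$ whose support is proper for $\pi$ and disjoint from $\Gamma$. Let $\Sigma$ be a component of this support. It is a branch of the closure of a stratum. Let $z=(z',q)$ be a generic point of $\Sigma$, so that $q\in\Omega$. If a real function $\psi$ vanishes on $\Sigma$, our section gives a nonzero class in $\mathcal H^a(R\Gamma_{\psi\ge0}\cK)_z$. Hence the conormal space of $\Sigma$ at $z$ lies in $SS(\cK)$. By Step 2, on the cone we have
\begin{equation}\label{eq:tangent}
0\oplus V(q)\subset T_z\Sigma .
\end{equation}

Let $T$ be the cone over the locus of $q$ over $k_0$. It dominates $X$, and by \eqref{eq:tangent} it has codimension at most $n$ in its stratum of $Q$. Mark the origin and the defects on the core. By \eqref{eq:good} and (C1), the family $\langle T\rangle$ has cost bounded independently of $d$, and degree at least $r-c$.

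Differentiating (C4) shows that $V(q)\supset\ker d\ev_0$. Here the term coming from $\phi$ is a multiple of the scaling field, which is tangent to $T$. At the origin, $d\ev_0$ is reduction modulo $\zeta$ in the module of local deformations.

By \eqref{eq:tangent} and generic smoothness, $\Sigma$ therefore contains $\{z'\}$ times an open subset of the fiber of $\ev_0$ through $q$. Since $\ev_0$ is dominant on $T$, it follows that $T$ is dense among the members of $\langle T\rangle$ with first marked point $0$. So $q$ lies on a general fiber of $\ev$.

The fibers of $\Sigma$ under $\pi$ are projective. By Corollary~\ref{cor:ends}, the fiber through $z$ contains $(\zeta-t)^{\mu m}s'$ for some fixed $s'$, some $1\le m\le m_0$, and all $t$. Letting $t\to\infty$ and rescaling gives a point of $\Gamma$. This contradiction proves the claim.

\emph{Step 4: conclusion.} Since $\alpha$ vanishes on $\bigcup U_j$, its image in $H^i(P_x^k,\cF)$ lifts to the cohomology of $\cF_{(P\setminus\Gamma)^k}$. By proper base change and adjunction, the map
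\[
R\Gamma\bigl(P_x^k,\cF_{(P\setminus\Gamma)^k}\bigr)\longrightarrow R\Gamma(\Omega_x^k,\cF)
\]
factors through the stalk at $b$ of $\Theta^k(\cF|_{\cB\times\Omega^k})$. By Step 3 this stalk lies in degrees $\ge k>i$. Step 1 now gives $\alpha=0$. \qed

\subsection{Proof of Proposition~\ref{prop:unglue}}

We construct a flow that shrinks the bubbles and hardly moves anything else. Let $f\in U_j$. In the coordinate $\zeta$ at $p_j$, its zeros form a cluster near $0$ and a cluster near $1$. Let $c$ and $\varrho$ be the centroid and diameter of the second cluster, which we call the bubble.

By Lemma~\ref{lem:tame}, if $U_j$ is small there are $C$-tame vectors $\xi_1,\dots,\xi_n$ whose values at $\infty$ are close to a fixed basis, with $C$ independent of $f$. Subtracting multiples of the scaling field, we may assume $\ell_\alpha(c)=0$. Consider the annulus $\frac12\sqrt\varrho<|\zeta-c|<2\sqrt\varrho$. Logarithmic differentiation of \eqref{eq:zeros} shows that on it the $\xi_\alpha$ are close to the fixed basis, and that $\xi=(\zeta-c)f'$ is $O(\sqrt\varrho)$. So
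\[
\xi=\sum(a_\alpha^++a_\alpha^-)\xi_\alpha,\qquad a^\pm_\alpha=O(\sqrt\varrho),
\]
with $a_\alpha^+$ holomorphic inside and $a_\alpha^-$ holomorphic outside.

The sections $\xi-\sum a^+_\alpha\xi_\alpha$ and $\sum a^-_\alpha\xi_\alpha$ patch to a tangent vector at $f$. Move the other marked points with velocity $\sum a_\alpha^-\ell_\alpha$. On the bubble we have $\ell_\alpha=O(\varrho)$. By Cauchy's estimates, the difference of two zeros in the bubble therefore has logarithmic derivative $-1+O(\sqrt\varrho)$. Every other difference among the zeros, the marked points and the origin has logarithmic derivative $O(\sqrt\varrho)$, and so do the coordinates of the $y_l$. The same estimates hold in the coordinate at any other marked point, since differences transform by products of differences.

Sum these vectors over $j\in I$, and replace each diameter by a smooth weighted norm $\varrho_j$ of the coefficients of the centered bubble. Then $\log\varrho_j$ has derivative $-1+O(\sum\sqrt{\varrho_l})$. The following all have derivative $O(\sum\sqrt{\varrho_l})$: the point of $\cB$, the coefficients of the quasimaps at the $p_j$ for $j\in I$, and the coefficients and logarithmic resultant norms of the rescaled bubbles and of the tuple formed by the remaining zeros. These bounds are open convex conditions on the derivatives of smooth functions. A partition of unity gives a vector field satisfying them.

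Along its flow each $\varrho_j$ decays exponentially, so the errors have small integral. Starting from a smaller neighborhood, the flow exists for all time and stays in $U_I$. The rescaled bubbles and the remaining tuple converge, and their resultants stay away from zero. Thus any compact family converges uniformly to a family of nodal curves. Each consists of a map in $Z^{d-\sum m_j}$ with an irreducible bubble attached near $p_j$ for each $j\in I$.

The space of stable maps is smooth there, with normal crossing boundary, so the family is homotopic to one obtained by gluing. The main component stays near $x$ on the disc around $p_j$ through the attaching point, and the based maps of degree $m_j$ form a trivial fibration near $x$. Hence the glued family comes from the product in the statement. \qed

\section{Details of the topological argument}

\subsection{Proof of Theorem~\ref{thm:top}}

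Let $\gamma_1,\dots,\gamma_l$ generate $\Pi$, and let $\gamma$ be as in Theorem~\ref{thm:ber}. That theorem with $i=0$ gives $\Pi[\gamma^{-1}]=H_2(X,\ZZ)$. Jovinelly, Lehmann and Riedl \cite[\S1.1]{JLR} proved that on a Fano manifold every rational ray in the interior of $\Nef$ is spanned by a very free rational curve. So the classes of the $\gamma_j$ span the cone $\Nef$ and generate the group $H_2(X,\ZZ)$. It follows that every nef class far enough from $\partial\Nef$ is the class of an element of $\Pi$.

Call $\alpha\in\Pi$ \emph{cofinal} if every element of $\Pi$ is a summand of a multiple of $\alpha$. The element $\gamma$ is cofinal, because $\Pi[\gamma^{-1}]$ is a group. Call $J\subset\{1,\dots,l\}$ cofinal if $\sum_{j\in J}\gamma_j$ is. Define
\[
E=\partial\Nef\ \cup\bigcup_{J\text{ not cofinal}}\ \sum_{j\in J}\mathbb R_{\ge0}[\gamma_j].
\]

Choose finitely many generators $a_\nu$ of $H_i(M)$, of classes $\beta_\nu$. By Theorem~\ref{thm:ber}, $H_i(\Top)$ is spanned by the translates of the $a_\nu$ by $\beta-\beta_\nu$. If $\beta$ is far from $\partial\Nef$, these classes come from $\Pi$. This proves surjectivity.

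The kernel of $H_i(M)\to H_i(M)[\gamma^{-1}]$ is finitely generated, since $\ZZ[\Pi]$ is Noetherian. So it is killed by a power of $\gamma$. Hence there is $t$ such that a monomial in the $\gamma_j$ kills the kernel as soon as the indices with exponent at least $t$ form a cofinal set. Any other monomial has class within a bounded distance of $E$. The kernel therefore vanishes in all classes far from $E$, which proves (1).

An interior rational ray of $E$ contains the class of an element $\alpha\in\Pi$ that is not cofinal. For large $m$, the class $m[\alpha]-[\gamma]$ comes from some $\alpha'\in\Pi$. Then $m\alpha$ and $\alpha'+\gamma$ have the same class, and only the second is cofinal. Two components of $M$ lying in one family of free maps are Galois conjugate over $k_0(X)$. Conjugation is an automorphism of $\Pi$, so it preserves cofinality. This proves (2). \qed

\subsection{Proofs of Corollaries~\ref{cor:iff} and \ref{cor:poly}}

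Every family of free maps passes through $x$, so (1) with $i=0$ implies (2). If (2) holds, then $C\cap E=0$ by Theorem~\ref{thm:top}(2). The distance from $\beta\in C$ to $E$ then grows linearly with $\beta$, and Theorem~\ref{thm:top}(1) gives (1).

Corollary~\ref{cor:poly} is the Hilbert--Serre theorem applied to the finitely generated graded module $H_i(M)\otimes\mathbb Q$. \qed

\begin{thebibliography}{99}

\bibitem{BLRT} R.~Beheshti, B.~Lehmann, E.~Riedl and S.~Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, arXiv:2010.06795.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Ber} D.~Beraldo, \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.

\bibitem{BM} A.~Bianchi and J.~Miller, \emph{Polynomial stability of the homology of Hurwitz spaces}, arXiv:2303.11194.

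\bibitem{BHMM} C.~Boyer, J.~Hurtubise, B.~Mann and R.~J.~Milgram, \emph{The topology of the space of rational maps into generalized flag manifolds}, Acta Math. 173 (1994).

\bibitem{BV} J.~Bryan and R.~Vakil, \emph{Based maps to Lagrangian Grassmannians, quivers, and Bott periodicity}, arXiv:2607.10956.

\bibitem{CJS} R.~Cohen, J.~Jones and G.~Segal, \emph{Stability for holomorphic spheres and Morse theory}, Contemp. Math. 258 (2000).

\bibitem{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, \emph{Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, preprint, 2025.

\bibitem{DT} R.~Das and P.~Tosteson, \emph{Homology of spaces of curves on blowups}, preprint, 2024.

\bibitem{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{EVW} J.~Ellenberg, A.~Venkatesh and C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

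\bibitem{FM} M.~Finkelberg and I.~Mirkovi\'c, \emph{Semi-infinite flags I}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).

\bibitem{Gu} M.~Guest, \emph{The topology of the space of rational curves on a toric variety}, Acta Math. 174 (1995).

\bibitem{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Finding large families of rational curves through Bend-and-Break}, arXiv:2608.27696.

\bibitem{JO} E.~Jovinelly and F.~Okamura, \emph{Rational curves on coindex 3 Fano varieties}, arXiv:2409.00834.

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{KM} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Li} J.~Li, \emph{The first two Betti numbers of the moduli spaces of vector bundles on surfaces}, Comm. Anal. Geom. 5 (1997).

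\bibitem{Seg} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).

\end{thebibliography}

\end{document}
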